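\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
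\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Embedded minimal surfaces of finite topology]{Embedded minimal surfaces of finite topology and non-uniqueness of catenoids in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Riemannian Heisenberg group $\nil$ contains properly embedded minimal surfaces with any finite number $k\geqslant2$ of ends and any sufficiently large genus. With two ends every genus occurs, and the surface can be taken asymptotic to any sufficiently small rotational catenoid. Hence Schoen's characterization of the catenoid fails in $\nil$. The surfaces are obtained by opening catenoidal necks between copies of an entire minimal graph and solving a period problem.
\end{abstract}

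\maketitle

\section{Introduction}

The subject of this paper is the topology of properly embedded minimal surfaces in the Heisenberg group $\nil$ with a left-invariant Riemannian metric. Graphs in this space are well understood. Fern\'andez and Mira \cite{FM09} classified the entire ones, Daniel and Hauswirth \cite{DH} proved that complete multigraphs are entire graphs, and Manzano \cite{Man} recently determined their extrinsic area growth.

Much less is known when the topology is not trivial. To our knowledge, the properly embedded examples of finite topology found so far are all discs or annuli. They include the entire graphs, the invariant surfaces of \cite{FMP}, and the horizontal catenoids and helicoids of \cite{DH}. The known examples with more topology are periodic \cite{AR,Car}. The construction of properly embedded surfaces of critical mean curvature with non-trivial topology is among the open problems of the survey \cite{FM10}; in $\nil$ these are the minimal surfaces. Our first result shows that finite positive genus and more than two ends both occur.

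\begin{thmintro}[see theorem \ref{main}]
For every $k\geqslant2$ there is an integer $g_k$ such that, for every $g\geqslant g_k$, the space $\nil$ contains a connected properly embedded minimal surface of genus $g$ with $k$ ends. One can take $g_2=0$ and $g_3=2$.
\end{thmintro}

The case of two ends has no Euclidean counterpart. By the theorems of Schoen \cite{Sch} and Collin \cite{Col}, the catenoid is the only connected properly embedded minimal surface of $\R^3$ with finite genus and two ends. Schoen's proof uses reflections in planes, which $\nil$ does not have. Our second result shows that his conclusion is false in $\nil$, even for rotationally symmetric data at infinity.

\begin{thmintro}[see theorem \ref{twoends}]
Let $g\geqslant1$. Every rotational catenoid of $\nil$ with a sufficiently small neck is asymptotic to a connected properly embedded minimal surface of genus $g$ with two ends.
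\end{thmintro}

Our surfaces degenerate in a way that resembles the degeneration in \cite{DH}. There a period problem is solved to produce catenoids that collapse onto a doubly covered punctured plane, and the collapse yields a half-space theorem. Here we start from several copies of a surface with the half-space property, open small catenoids between them, and solve a period problem for the positions of the necks. To first order, the gap between two consecutive copies is a positive Jacobi field. On the vertical planes of \cite{DH} such a field is constant, as in $\R^3$. We use instead the surface $\{x_3=0\}$, whose half-space property is due to Abresch and Rosenberg \cite{AR}. The gap is then a multiple of the angle function, which has a strict maximum. This maximum acts on the necks as a quadratic potential, and it balances configurations that cannot be balanced in $\R^3$.

Several ideas are borrowed. The logarithmic interaction of the necks and the concavity condition for embeddedness are those of Traizet \cite{Tra} in $\R^3$. The description of the sheets by singular Jacobi fields is the linearized doubling of Kapouleas \cite{Kap} and Kapouleas--McGrath \cite{KM}; see also \cite{CS} for its electrostatic form. The linear analysis on catenoids is of the kind used by Mazzeo and Pacard \cite{MP}. The compactification of the ends comes from Cartier and Hauswirth \cite{CH} and Cartier \cite{Car}. We use the freedom that it leaves at infinity to remove the last error in the period problem, so that non-degenerate configurations are not needed. For minimal surfaces of positive genus in $\mathbb H^2\times\R$, see \cite{Mor,MMR}.

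We do not determine the least possible value of $g_k$ for $k\geqslant3$, and we obtain no example with one end (see remark \ref{oneend}).

Section \ref{prelim} contains the material on ends and Jacobi fields. In section \ref{finite} we state a general existence theorem and deduce our first result, assuming the later sections. Section \ref{family} presents the singular Jacobi fields. In section \ref{necks} we open the necks, and in section \ref{period} we solve the period problem. Section \ref{catenoid} treats the surfaces with two ends. Two lemmas on configurations of points are proved in section \ref{appendix}.

\section{Preliminaries}\label{prelim}

\subsection{Minimal graphs and conical ends}

We view $\nil$ as $\R^3$ with the metric
$$\rmd r^2+r^2\rmd\theta^2+\Big(\rmd x_3-\frac{r^2}2\rmd\theta\Big)^2,\qquad x_1+\rmi x_2=re^{\rmi\theta}.$$
The vertical translations, the rotations about the $x_3$-axis and the map $\iota(x_1,x_2,x_3)=(x_1,-x_2,-x_3)$ are isometries. By mean curvature we mean the trace of the second fundamental form.

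For a graph $x_3=f(r,\theta)$ set $P=f_r$ and $\Theta=f_\theta/r-r/2$. Its mean curvature for the upward normal is
$$H=\frac{(1+\Theta^2)f_{rr}-2P\Theta\,(f_\theta/r)_r+(1+P^2)(f_{\theta\theta}/r^2+f_r/r)}{(1+P^2+\Theta^2)^{3/2}}.$$
Put $\rho=1/r$, $f=v/\rho$ and $Z=\rho v_\theta-\frac12$. Then $P=v-\rho v_\rho$, $\Theta=Z/\rho$ and
\begin{equation}\label{compactified}
H=\rho^4\,\frac{(\rho^2+Z^2)v_{\rho\rho}+2PZv_{\rho\theta}+(1+P^2)(v_{\theta\theta}+P)}{(\rho^2(1+P^2)+Z^2)^{3/2}}.
\end{equation}

\begin{defn}
A \emph{conical end} is a graph $x_3=r\,v(1/r,\theta)$ over the exterior of a disc, where $v$ is of class $C^2$ up to $\rho=0$.
\end{defn}

The rotational catenoid $\cC_a$ with neck $a>0$ is given by
\begin{equation}\label{rotational}
x_3=\pm\int_a^r\frac{a\sqrt{1+u^2/4}}{\sqrt{u^2-a^2}}\,\rmd u=\pm\frac a2r+O(1).
\end{equation}
It is a properly embedded minimal annulus with two conical ends.

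\subsection{The umbrella}

The umbrella is the entire minimal graph $\cU=\{x_3=0\}$. With $r=2\tan s$, its metric and the vertical component of its upward unit normal $N$ are
$$\lambda^2(\rmd s^2+\sin^2s\,\rmd\theta^2),\quad\lambda=\frac2{\cos^2s},\qquad\text{and}\qquad\nu=\cos s.$$
So we identify $\cU$ with the interior of the closed unit hemisphere $D=\{s\leqslant\pi/2\}$, whose pole we call $o$. The conformal coordinate $\zeta=\tan(s/2)e^{\rmi\theta}$ is, up to a rotation, the harmonic Gauss map used in \cite{DH}. The symbols $\Delta$ and $\dist$ refer to the round metric of $D$.

Let $\chi(s)$ be a cut-off function equal to $1$ for $s\leqslant\pi/6$ and to $0$ for $s\geqslant\pi/3$. Using the linear structure of $\R^3$, set
$$\Psi(\omega,t)=\chi\exp_\omega(tN)+(1-\chi)\big(\omega+(0,0,t/\nu)\big),\qquad\omega\in\cU.$$
At $t=0$ the normal component of $\partial_t\Psi$ is $1$, and for $s\geqslant\pi/3$ the map $\Psi$ moves points vertically. Hence $\Psi$ is a proper embedding of $\cU\times[-t_0,t_0]$ for some $t_0>0$. We use $(\omega,t)$ as coordinates; near $o$ they are Fermi coordinates. The rotations act only on $\omega$, and $\iota(\zeta,t)=(\bar\zeta,-t)$. The graph $t=\vp(\omega)$ of a small function $\vp\in C^2(D)$ has a conical end, with $v=\vp/(2\sin s)$.

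\begin{lemma}\label{operator}
Let $\cM(\vp)$ be $\lambda^2$ times the mean curvature of the graph $t=\vp(\omega)$, for $\vp$ small in $C^1$. Then $\cM(\vp)$ is a smooth function of $\omega\in D$ and of the $2$-jet of $\vp$, up to $\partial D$. We have $\cM(0)=0$, and the linearization of $\cM$ at $0$ is $\cL=\Delta+2$.
\end{lemma}

\begin{proof}
Smoothness at $\partial D$ follows from \eqref{compactified}, since $\lambda^2\rho^4=(1+4\rho^2)^2/4$. The linearization is $\lambda^2$ times the Jacobi operator of $\cU$, so it has the form $\Delta+V$. It annihilates the Jacobi field $\nu$, whence $V=2$.
\end{proof}

\subsection{Jacobi fields on the hemisphere}

The Dirichlet kernel of $\cL$ is spanned by the positive function $\nu$. We use the boundary conditions
\begin{equation}\label{bc}
v\text{ is constant on }\partial D,\qquad\int_{\partial D}\partial_sv=0.
\end{equation}
Under these conditions $\cL v=f$ has a unique solution, with the usual Schauder estimates. Indeed, the boundary value $c$ is determined by $\int_D(f-2c)\nu=0$, and the remaining multiple of $\nu$ is determined by the second condition.

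For an interior point $p$, let $\Gamma(\cdot,p)$ solve $\cL\Gamma=2\pi\delta_p$ with \eqref{bc}. For $q\in\C$ and $L$ large, $q/\sqrt L$ denotes the point of $D$ with $se^{\rmi\theta}=q/\sqrt L$.

\begin{lemma}\label{green}
The function $\Gamma$ has the following properties.
\begin{itemize}
\item[1.] It is symmetric, and $\Gamma(\cdot,p)=\nu(p)$ on $\partial D$.
\item[2.] For $p$ in a compact subset of the interior, $\Gamma(\cdot,p)-\log\dist(\cdot,p)$ is bounded in $C^1(D)$.
\item[3.] When $L\to\infty$, $\Gamma(q/\sqrt L,q'/\sqrt L)+\frac12\log L$ converges to $\log|q-q'|$ plus a constant, smoothly on compact subsets of $\{q\ne q'\}$.
\item[4.] There is a smooth symmetric function $R$ such that, for $p$ near $o$ and in normal coordinates $x$ at $p$ for the metric of $\cU$,
$$\Gamma(x,p)=\log|x|+R(x,p)+O\big(|x|^2\,\big|\log|x|\big|\big).$$
This expansion can be differentiated in $x$.
\end{itemize}
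\end{lemma}

\begin{proof}
Assertion 1 is Green's formula, applied to two functions $\Gamma(\cdot,p)$, $\Gamma(\cdot,p')$ and then to $\Gamma(\cdot,p)$ and $\nu$. Let $d=\dist(\omega,p)$. The function $1+\cos d\,\log\tan(d/2)$ solves $\cL v=2\pi\delta_p$ on $D$. So $\Gamma-\cos d\,\log d$ is smooth in $(\omega,p)$, which gives 2 and 3. It also gives 4, because $|x|=\sqrt{\lambda(\omega)\lambda(p)}\,d\,(1+O(d^2))$ and $d/|x|$ is smooth in polar coordinates at $p$.
\end{proof}

Let $\cX\subset\C^n$ be the set of $n$-tuples of distinct points.

\begin{lemma}\label{interpolation}
Let $K\subset\cX$ be compact, $q\in K$ and $p_i=q_i/\sqrt L$, with $L$ large. Any values and gradients at $p_1,\dots,p_n$ are those of a smooth solution $J$ of $\cL J=0$ on $D$. One can choose $J$ linear in these data and continuous in $(L,q)$, with $\|J\|_{C^l(D)}$ at most $C_lL^n$ times the norm of the data.
\end{lemma}

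\begin{proof}
The functions $(l+\nu)\zeta^l$, $l\geqslant0$, are annihilated by $\cL$. Put $\xi=\sqrt L\,\zeta$. For each polynomial $F(\xi)$ of degree less than $2n$ we thus have a solution
$$J=\re(\xi F)'+(\nu-1)\re F.$$
The map $F\mapsto(\xi F)'$ is bijective on these polynomials, and $\xi(p_i)\to q_i/2$. Consider those $F$ for which $(\xi F)'$ is real at all the points $\xi(p_i)$. By Hermite interpolation, taking the $1$-jets of $\re(\xi F)'$ at these points is an isomorphism onto $\R^{3n}$ with bounded inverse. The term $(\nu-1)\re F$ changes this map by $O(1/L)$. We conclude since $|\xi|\leqslant\sqrt L$ on $D$.
\end{proof}

\section{Surfaces of finite topology}\label{finite}

We fix an integer $k\geqslant2$, positive integers $n_1,\dots,n_{k-1}$ and positive numbers $c_1,\dots,c_{k-1}$. There will be $k$ sheets, and $n_j$ necks of relative size $c_j$ between the sheets $j$ and $j+1$. We number the necks by $i=1,\dots,n$, where $n=\sum n_j$. We write $\ell(i)=j$ if the neck $i$ joins the sheets $j$ and $j+1$, and we call $j$ its level. We set $m_i=c_{\ell(i)}$ and
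$$\kappa_{ii'}=\begin{cases}2&\text{if }\ell(i)=\ell(i'),\\-1&\text{if }|\ell(i)-\ell(i')|=1,\\0&\text{otherwise.}\end{cases}$$
The energy of a configuration $q\in\cX$ is
\begin{equation}\label{energy}
\cE(q)=\sum_{i<i'}\kappa_{ii'}m_im_{i'}\log|q_i-q_{i'}|-\sum_im_i^2|q_i|^2.
\end{equation}

\begin{defn}
The data $(n_j,c_j)$ are \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[1.] With $Q_j=n_jc_j$ and $Q_0=Q_k=0$, we have
\begin{equation}\label{concave}
2Q_j>Q_{j-1}+Q_{j+1}\qquad(1\leqslant j\leqslant k-1).
\end{equation}
\item[2.] There is a compact set $K\subset\cX$ with this property: every smooth function defined near $K$, whose first and second derivatives are close enough on $K$ to those of $\cE$, has a critical point in $K$.
\end{itemize}
\end{defn}

The next theorem is proved in sections \ref{family}--\ref{period}, and the two lemmas in section \ref{appendix}.

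\begin{thm}\label{gluing}
For admissible data, $\nil$ contains a connected properly embedded minimal surface of genus $n-k+1$ with exactly $k$ ends, all conical.
\end{thm}

\begin{lemma}\label{three}
Let $k=3$, $n_1=1$, $n_2\geqslant3$, $c_2=1$ and $n_2/2<c_1<n_2-1$. These data are admissible.
\end{lemma}

\begin{lemma}\label{many}
Let $k\geqslant3$. For every sufficiently large $n$ there are admissible data with $\sum n_j=n$.
\end{lemma}

\begin{thm}\label{main}
For every $k\geqslant2$ there is an integer $g_k$ such that, for every $g\geqslant g_k$, the space $\nil$ contains a connected properly embedded minimal surface of genus $g$ with exactly $k$ ends, all conical. One can take $g_2=0$ and $g_3=2$.
\end{thm}

\begin{proof}
For $k=2$ use the catenoids \eqref{rotational} and theorem \ref{twoends}. For $k=3$, theorem \ref{gluing} and lemma \ref{three} give every genus $n_2-1\geqslant2$. For $k\geqslant4$ use theorem \ref{gluing} and lemma \ref{many}.
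\end{proof}

\begin{rem}\label{oneend}
For conical ends the restriction $k\geqslant2$ is necessary. Let $\Sigma$ be a connected properly embedded minimal surface whose only end is conical. If $\Sigma$ met one of its upward translates, there would be a highest such translate, contrary to the maximum principle. So $\Sigma$ projects injectively to $\R^2$ and has genus zero.
\end{rem}

\section{The family of singular Jacobi fields}\label{family}

In sections \ref{family}--\ref{period} we fix data satisfying \eqref{concave} and a compact set $K\subset\cX$. The parameter $L$ is large and
$$\ve=e^{-L}.$$
We write $\tO(A)$ for a quantity bounded by $L^CA$. All constants are independent of $L$ and of $q\in K$.

Let $p_i=q_i/\sqrt L$ and $a_i=\ve\alpha_i$, where $\alpha_i$ is close to $m_i$. Define $C_1,\dots,C_k$ by $C_{j+1}-C_j=2c_j$ and $\sum C_j=0$. The sheet $j$ will be close to the graph of
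$$\vp_j=\ve LC_j\,\nu+\sum_{\ell(i)=j-1}a_i\Gamma(\cdot,p_i)-\sum_{\ell(i)=j}a_i\Gamma(\cdot,p_i).$$
We denote by $P_j$ the set of poles of $\vp_j$. Thus $\cL\vp_j=0$ on $D\setminus P_j$.

Near $p_i$ we always use normal coordinates $x$ of $\cU$ centred at $p_i$. We write $\vp^+=\vp_{\ell(i)+1}$ and $\vp^-=\vp_{\ell(i)}$. By lemma \ref{green}, for $\ve\leqslant|x|\leqslant1/L$ we have an expansion
\begin{equation}\label{expansion}
\vp^\pm=\pm a_i\log|x|+h_i^\pm+G_i^\pm\cdot x+\tO(\ve|x|^2),
\end{equation}
which can be differentiated. Here $h_i^\pm$ and $G_i^\pm$ are $\tO(\ve)$.

The two halves of a Euclidean catenoid of waist $a_i$ centred at height $b_i$ are
\begin{equation}\label{halves}
t=b_i\pm a_i\arcosh\frac{|x|}{a_i}=b_i\pm a_i\log\frac{2|x|}{a_i}+O\Big(\frac{\ve^3}{|x|^2}\Big).
\end{equation}
We take $b_i=(h_i^++h_i^-)/2$. The constant terms of \eqref{expansion} and \eqref{halves} then agree if and only if
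\begin{equation}\label{matching}
h_i^+-h_i^-=2a_i\log(2/a_i).
\end{equation}
We call $G_i=G_i^+-G_i^-$ the \emph{force} at $p_i$.

\begin{prop}\label{reduced}
For $L$ large and $q$ in a fixed neighbourhood of $K$, the system \eqref{matching} has a unique solution $\alpha(q)$ close to $(m_1,\dots,m_n)$, and $\alpha_i\to m_i$ when $L\to\infty$. There is a smooth function $\cE_L(q)$ whose differential with respect to $p_i$ is $\alpha_iG_i/\ve$. Moreover $\nabla\cE_L\to\nabla\cE$ smoothly near $K$.
\end{prop}

\begin{proof}
Consider
\begin{align*}
E(\alpha,q)={}&\sum_i\Big[2Lm_i\alpha_i\nu(p_i)+\alpha_i^2\Big(R(p_i,p_i)+\log\frac{\alpha_i}2-L-\frac12\Big)\Big]\\
&+\sum_{i<i'}\kappa_{ii'}\alpha_i\alpha_{i'}\Gamma(p_i,p_{i'}).
\end{align*}
For the neck $i$ we have
$$\vp^+-\vp^-=2\ve Lm_i\nu+2a_i\Gamma(\cdot,p_i)+\sum_{i'\ne i}\kappa_{ii'}a_{i'}\Gamma(\cdot,p_{i'}).$$
Since $R$ and $\Gamma$ are symmetric, it follows that
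$$\ve\,\partial_{\alpha_i}E=h_i^+-h_i^--2a_i\log(2/a_i),\qquad\ve\,\rmd_{p_i}E=\alpha_iG_i.$$
By lemma \ref{green}, $(2L)^{-1}\partial_{\alpha_i}E$ converges smoothly to $m_i-\alpha_i$. The implicit function theorem gives $\alpha(q)$, which converges smoothly to $(m_i)$.

Set $\cE_L(q)=E(\alpha(q),q)$, so that $\nabla\cE_L=(\nabla_qE)(\alpha(q),q)$. The last assertion follows from lemma \ref{green} and from $2L\nu(p_i)=2L-|q_i|^2+O(1/L)$.
\end{proof}

From now on $\alpha=\alpha(q)$.

\begin{lemma}\label{order}
There is $c>0$ such that, outside the discs $|x|<\ve^{2/3}$ about the points $p_i$, we have $\vp_{j+1}-\vp_j\geqslant c\,\ve$. In the part $s\leqslant\pi/6$ of this set we have $\vp_{j+1}-\vp_j\geqslant c\,\ve L$.
\end{lemma}

\begin{proof}
The functions $\Gamma(\cdot,p_i)$ are uniformly bounded above. At any point of the given set, one of them is at least $-\frac23L-C$ and all the others are at least $-C\log L$. Hence
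$$\vp_{j+1}-\vp_j\geqslant2\ve Lc_j\Big(\nu-\frac23-o(1)\Big),$$
which settles the case $s\leqslant\pi/6$.

For $s\geqslant\pi/6$, assertions 1 and 2 of lemma \ref{green} give $\Gamma(\cdot,p_i)=\nu(p_i)+O(\nu)$. So
$$\vp_{j+1}-\vp_j\geqslant\ve(2Lc_j-C)\nu+\ve\big(2Q_j-Q_{j-1}-Q_{j+1}-o(1)\big),$$
and we use \eqref{concave}.
\end{proof}

We need one more parameter,
$$z=(z_1,\dots,z_n)\in(\R^2)^n,\qquad|z|\leqslant\ve^{21/20}.$$
Let $J_j$ be the function given by lemma \ref{interpolation} that vanishes at all the $p_i$, and whose gradient at $p_i$ is $z_i$ if $\ell(i)=j-1$ and $0$ otherwise. \emph{We replace $\vp_j$ by $\vp_j+J_j$.} Since $J_j=\tO(\ve^{21/20})$, lemma \ref{order} remains true. So do \eqref{expansion} and \eqref{matching}. We keep the notation $G_i$ for the force at $z=0$, so that now
\begin{equation}\label{newforce}
G_i^+-G_i^-=G_i+z_i.
\end{equation}

\section{Opening the necks}\label{necks}

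In this section we associate with $(L,q,z)$ an embedded surface that is minimal except near the waists of its necks.

\subsection{The approximate surface}

We define a compact surface $S\subset D\times[-t_0,t_0]$ as follows. Take the graphs of the $\vp_j$, each with the discs $|x|<2\ve^{2/3}$ about its poles removed. Over $|x|\leqslant\ve^{2/3}$ insert the catenoid
\begin{equation}\label{param}
x=a_i\cosh\sigma\,(\cos\vartheta,\sin\vartheta),\qquad t=b_i+a_i\sigma.
\end{equation}
Over the annulus in between, interpolate between \eqref{halves} and $\vp^\pm$ with a fixed cut-off function of $|x|/\ve^{2/3}$. The circles $\sigma=0$ divide $S$ into $k$ sheets. Using $x$ and the sheet, we extend the coordinates $(\sigma,\vartheta)$ to $|x|\leqslant1/L$. We call $\{|\sigma|\leqslant2\}$ the \emph{core} of the neck.

We orient $S$ by the normal that points up on the even sheets and down on the odd ones. Let $\Xi$ be a transverse vector field along $S$, equal to $(-1)^j\partial_t$ on the sheet $j$ outside the cores. On the cores we choose it independent of $L$ in the coordinates \eqref{param}, and equivariant under the symmetries of the catenoid. Its component $\mu(\sigma)$ along the Euclidean unit normal of \eqref{param} is positive, and equals $|\tanh\sigma|$ for $|\sigma|\geqslant2$.

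For a small function $v$ on $S$, let $S_v=\{y+v(y)\Xi(y)\}$, the sum being taken in the coordinates $(x,t)$ on the cores. Let $\cH(v)(y)$ be the mean curvature of $S_v$ in $\nil$ at the point corresponding to $y$, multiplied by $\lambda(y)^2$. We write
$$\cH(v)=\cH(0)+\Lambda v+\cN(v),$$
where $\Lambda$ is the linearization at $0$. The corresponding operator for the Euclidean catenoid \eqref{param} is
$$\Lambda_iv=\frac{\lambda(p_i)^2}{a_i^2\cosh^2\sigma}\,T(\mu v),\qquad T=\partial_\sigma^2+\partial_\vartheta^2+2\sech^2\sigma.$$

On the sheet $j$ put $d=\dist(\cdot,P_j)$. Then $d\geqslant c\,\ve$, and $d$ is comparable to $|x|$ on the necks. Give $S$ the metric induced by the product $D\times\R$. We define $\|v\|_{l,\beta}$ as the supremum over $y\in S$ of $d(y)^{-\beta}$ times the $C^{l,1/2}$ norm of $v$ on the ball of radius $d(y)/10$ about $y$, this ball being dilated to unit size. The same definition applies on $D\setminus P_j$ and on the complete catenoid \eqref{param}, where we take $d=|x|$. We abbreviate
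$$\|v\|=\|v\|_{2,1/4},\qquad\|f\|_*=\|f\|_{0,-7/4}.$$

\begin{lemma}\label{estimates}
The following estimates hold.
\begin{itemize}
\item[1.] $\|\cH(0)\|_*=\tO(\ve^{7/6})$.
\item[2.] If $\|v\|,\|v'\|\leqslant\ve$, then
$\|\cN(v)-\cN(v')\|_*\leqslant C\ve^{-3/4}(\|v\|+\|v'\|)\|v-v'\|$.
\item[3.] If $v$ is supported in the part $|x|\leqslant2\ve^{1/4}$ of the neck $i$, then $\|\Lambda v-\Lambda_iv\|_*=\tO(\ve^{1/4})\|v\|$.
\item[4.] If $v$ vanishes on the part $|x|\leqslant\ve^{3/4}$ of every neck, then $\|\Lambda v-\cL v\|_*=\tO(\ve^{1/4})\|v\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y\in S$ and dilate by $1/d$, where $d=d(y)$. The surface, the field $\Xi$ and the ambient metric then have bounded derivatives of all orders near $y$. Near $\partial D$ we use lemma \ref{operator} in place of the metric. So $d\,\cH(v)$ is a smooth function, with bounded derivatives, of the dilated $2$-jet of $v/d$. This jet has size at most $C\|v\|d^{-3/4}$. Taylor's formula and $d\geqslant c\,\ve$ give 2.

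On a neck we have $t=\tO(\ve)$, so the dilated metric differs from the Euclidean metric of the coordinates $(x,t)$ by $\tO(d)$. By \eqref{expansion}, \eqref{halves} and \eqref{matching}, the surface $S$ differs from \eqref{param} by
\begin{equation}\label{difference}
\tO(\ve d+\ve^3d^{-2})=\tO(\ve d)\qquad\text{for }\ve^{2/3}\leqslant|x|\leqslant1/L.
\end{equation}
After dilation this difference is $\tO(\ve)$. This gives 3. It also gives $\cH(0)=\tO(1)$ for $|x|\leqslant2\ve^{2/3}$, which contributes $\tO((\ve^{2/3})^{7/4})=\tO(\ve^{7/6})$ to $\|\cH(0)\|_*$.

Outside the parts $|x|\leqslant\ve^{3/4}$ of the necks, the dilated surface is a graph of size $\tO(\ve/d)$ over $\{t=0\}$. This gives 4. Finally, where $S$ is the graph of $\vp_j$, the equation $\cL\vp_j=0$ gives $\cH(0)=\tO(\ve^2d^{-3})$. Since $d\geqslant c\,\ve^{2/3}$ there, the contribution to $\|\cH(0)\|_*$ is $\tO(\ve^2d^{-5/4})=\tO(\ve^{7/6})$.
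\end{proof}

\subsection{The linear problem}

Fix a smooth even function $\psi(\sigma)\geqslant0$, supported in $[-1,1]$ and not identically zero. Let $\cZ_i$ be the span of $\psi\cos\vartheta$ and $\psi\sin\vartheta$ on the neck $i$, and let $\cZ=\bigoplus\cZ_i$. In the next two lemmas $\beta\in(0,1)$. The constants depend on $\beta$, but the linear maps do not.

\begin{lemma}\label{inner}
On the complete catenoid \eqref{param} there is a linear map $f\mapsto v$ with $\Lambda_iv-f\in\cZ_i$ and $\|v\|_{2,\beta}\leqslant C\|f\|_{0,\beta-2}$. It commutes with the symmetries of the catenoid.
\end{lemma}

\begin{proof}
By scaling and interior estimates, it suffices to solve $Tu=f$ modulo $\cZ_i$ when $|f|\leqslant\cosh^\beta\sigma$, with the $L^2$ norm of $u(\sigma,\cdot)$ at most $C\cosh^\beta\sigma$. We separate the Fourier modes in $\vartheta$.

For the mode $0$ we take zero Cauchy data at $\sigma=0$. The homogeneous solutions are $\tanh\sigma$ and $\sigma\tanh\sigma-1$. So the kernel of the variation of constants is bounded by $2+|\sigma-\sigma'|$, and the bound follows from $\beta>0$.

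For the modes $\pm1$ the operator is $\partial_\sigma^2-1+2\sech^2\sigma$. Since $\beta<1$, it is a compact perturbation of an isomorphism of the weighted spaces. Its kernel is spanned by $\sech\sigma$, and its range is the orthogonal of this function. We add to $f$ the element of $\cZ_i$ that puts it in the range, and we normalize the solution to vanish at $\sigma=0$.

On the remaining modes $-T$ is coercive, so we can solve on finite cylinders with zero boundary values. Where it is positive, the $L^2$ norm $U(\sigma)$ of the solution satisfies $U''\geqslant2U-C\cosh^\beta\sigma$. Since $(\cosh^\beta\sigma)''\leqslant\cosh^\beta\sigma$, the maximum principle gives $U\leqslant C\cosh^\beta\sigma$, and we pass to the limit. Comparison with $\cosh\sigma$ shows that the solution is unique.
\end{proof}

\begin{lemma}\label{outer}
On $D\setminus P_j$ there is a linear map $f\mapsto v$ with $\cL v=f$ and $\|v\|_{2,\beta}=\tO(1)\|f\|_{0,\beta-2}$.
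\end{lemma}

\begin{proof}
Let $\|f\|_{0,\beta-2}=1$, and let $v_0$ solve $\cL v_0=f$ on $D$ with \eqref{bc}. Split $f$ by a cut-off function into a part supported near $o$ and a part supported away from $o$. The second part is handled by Schauder estimates. The first is integrated against $\Gamma/(2\pi)$. By lemma \ref{green} we get $|v_0|\leqslant C$ and
$$|\nabla v_0(\omega)|\leqslant C+C\sum_{p\in P_j}\int_D\frac{\dist(y,p)^{\beta-2}}{\dist(y,\omega)}\,\rmd y\leqslant Cd(\omega)^{\beta-1}.$$
Hence $|v_0(\omega)-v_0(p)|\leqslant Cd(\omega)^\beta$, where $p$ is the point of $P_j$ nearest to $\omega$.

Let $J$ be given by lemma \ref{interpolation}, with the same values as $v_0$ at the points $p_i$ and zero gradients. Then $v=v_0-J$ is $\tO(d^\beta)$. Scaled Schauder estimates complete the proof.
\end{proof}

\begin{lemma}\label{parametrix}
There are linear operators $\cP$ and $\cR$ on $S$ such that
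$$\Lambda\cP f-f-\cR f\in\cZ,\qquad\|\cP f\|=\tO(1)\|f\|_*,\qquad\|\cR f\|_*=\tO(\ve^{1/32})\|f\|_*.$$
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\eta_{i,\gamma}$ be $\eta(|x|/\ve^\gamma)$ on the neck $i$ and $0$ elsewhere on $S$. Assume $\|f\|_*=1$, and set
$$f_i=\eta_{i,1/2}f,\qquad f_0=f-\sum_if_i.$$
Let $v_i$ be given by lemma \ref{inner} for $f_i$. Let $v_0$ be given on each sheet by lemma \ref{outer} for $f_0$. We define
$$\cP f=\sum_i\eta_{i,1/4}\,v_i+\Big(1-\sum_i\eta_{i,3/4}\Big)v_0.$$
The bound on $\cP$ is the case $\beta=1/4$ of the two lemmas.

By lemma \ref{estimates}, up to an error $\tO(\ve^{1/4})$ we may replace $\Lambda$ by $\Lambda_i$ on the $i$-th term and by $\cL$ on the last one. We then obtain $f$, an element of $\cZ$, and commutators with the cut-off functions.

The support of $f_i$ gives $\|f_i\|_{0,1/8-2}\leqslant C\ve^{1/16}$. So, by the case $\beta=1/8$ of lemma \ref{inner}, the norm $\|v_i\|$ restricted to $|x|\sim\ve^{1/4}$ is $O(\ve^{1/16-1/32})$. In the same way $\|f_0\|_{0,1/2-2}\leqslant C\ve^{-1/8}$. By the case $\beta=1/2$ of lemma \ref{outer}, the norm $\|v_0\|$ restricted to $|x|\sim\ve^{3/4}$ is $\tO(\ve^{-1/8+3/16})$. The commutators are therefore $\tO(\ve^{1/32})$.
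\end{proof}

\subsection{The perturbed surface}

\begin{prop}\label{solve}
For $L$ large there is a function $v$ on $S$ with
$$\cH(v)\in\cZ,\qquad\|v\|=\tO(\ve^{7/6}).$$
The surface $S_v$ depends continuously on $(L,q,z)$ in the $C^2$ topology.
\end{prop}

\begin{proof}
On the ball $\|f\|_*\leqslant\ve^{9/8}$ consider the map
$$f\mapsto-\cH(0)-\cR f-\cN(\cP f).$$
By lemmas \ref{estimates} and \ref{parametrix}, its Lipschitz constant is $\tO(\ve^{1/32})$ and its value at $0$ is $\tO(\ve^{7/6})$. So it has a unique fixed point $f$, and $v=\cP f$ has the required properties.

Take a convergent sequence of parameters, and identify the surfaces $S$ by diffeomorphisms converging to the identity. The fixed points are bounded in $C^{0,1/2}$, so a subsequence converges in $C^{0,1/4}$. The operators constructed above pass to the limit under this convergence. The limit is therefore the unique fixed point for the limit parameters, which proves continuity.
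\end{proof}

We denote by $\Sigma=\Sigma(L,q,z)\subset\nil$ the image under $\Psi$ of the interior of $S_v$.

\begin{prop}\label{embedded}
For $L$ large, $\Sigma$ is connected and properly embedded. It has genus $n-k+1$ and $k$ ends, all conical.
\end{prop}

\begin{proof}
We have $v=o(\ve)$. Outside the discs $|x|<2\ve^{2/3}$, the surface $S_v$ consists of $k$ graphs, which are disjoint up to $\partial D$ by lemma \ref{order}.

Consider the disc about $p_i$, and let $x_0$ be a point of its boundary. The neck stays within $O(\ve)$ of the slab $\vp^-(x_0)\leqslant t\leqslant\vp^+(x_0)$. The other sheets oscillate by $o(\ve)$ over the disc. At $x_0$ they are at distance at least $c\,\ve L$ from this slab and from one another. So they meet neither the neck nor one another.

The neck itself is embedded. Indeed, its part $|\sigma|\leqslant4$, dilated by $1/a_i$, converges in $C^2$ to a piece of catenoid. Its parts $\sigma\geqslant2$ and $\sigma\leqslant-2$ are graphs lying on opposite sides of $\{t=b_i\}$.

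Thus $S_v$ is a compact embedded surface, and $\Sigma$ is properly embedded with $k$ conical ends. It is made of $k$ discs joined by $n$ tubes, with at least one tube at each level. So it is connected and its Euler characteristic is $k-2n$, which gives the genus.
\end{proof}

\section{The period problem}\label{period}

Let $\delta=\ve^{1/12}$, and let $\Sigma_i$ be the part $|x|\leqslant\delta$ of the neck $i$ of $\Sigma$. For $e\in\R^2$ let $Y_e$ be the vector field with constant components $(e,0)$ in the coordinates $(x,t)$. We define the \emph{period} $\Phi_i\in\R^2$ by
$$\Phi_i\cdot e=\int_{\Sigma_i}\langle\vec H,Y_e\rangle,$$
where $\vec H$ is the mean curvature vector.

\begin{lemma}\label{vanish}
If $L$ is large and all the $\Phi_i$ vanish, then $\Sigma$ is minimal.
\end{lemma}

\begin{proof}
The mean curvature vanishes outside the cores. On the core $i$ it is $\lambda^{-2}\psi(\sigma)\,A\cdot(\cos\vartheta,\sin\vartheta)$ for some $A\in\R^2$. There, for $|e|=1$, the normal component of $Y_e$ is $\pm\sech\sigma\ e\cdot(\cos\vartheta,\sin\vartheta)+o(1)$. The area element is $a_i^2\cosh^2\sigma\,(1+o(1))\,\rmd\sigma\,\rmd\vartheta$. If $A\ne0$, the choice $e=A/|A|$ gives $\Phi_i\cdot e\ne0$.
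\end{proof}

\begin{prop}\label{flux}
We have $\Phi_i=-2\pi a_i(G_i+z_i)+\tO(\ve^2\delta)$.
\end{prop}

\begin{proof}
Let $|e|=1$ and $Y=Y_e$. The first variation formula gives
\begin{equation}\label{firstvariation}
\Phi_i\cdot e=\int_{\partial\Sigma_i}\langle Y,\mathrm{conormal}\rangle-\int_{\Sigma_i}\dv_\Sigma Y.
\end{equation}
The same expression vanishes for the minimal disc $\{t=0,\,|x|\leqslant\delta\}$. We subtract it twice from \eqref{firstvariation}, once for each sheet.

The ambient metric is $g_t+\rmd t^2$, where $g_t=\mathrm{Id}+O(|x|^2+|t|)$ and $\partial_xg_t=O(|x|+|t|)$. The area element of a graph $t=u(x)$ is $F(x,u,Du)\,\rmd x$, with
$$F(x,t,\xi)=\sqrt{\det g_t}\,\sqrt{1+g_t^{-1}(\xi,\xi)}.$$
Let $\mathbf n=x/|x|$. On such a graph the boundary and interior integrands of \eqref{firstvariation}, with respect to the Euclidean measures in $x$, are
$$F\,e\cdot\mathbf n-(e\cdot Du)(F_\xi\cdot\mathbf n)\qquad\text{and}\qquad e\cdot F_x.$$
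Put $F^0=F(x,0,0)$. Since $\cU$ is minimal, $\partial_t\det g_t=0$ at $t=0$ for all $x$. Hence, for bounded $\xi$,
\begin{align*}
F-F^0&=\tfrac12|\xi|^2+O\big(t^2+(|x|^2+|t|)|\xi|^2+|\xi|^4\big),\\
F_\xi&=\xi+O\big((|x|^2+|t|)|\xi|+|\xi|^3\big),\\
F_x-F^0_x&=O\big(t^2+(|x|+|t|)|\xi|^2\big).
\end{align*}

We first estimate the interior term. The core and the corresponding part $|x|\leqslant a_i\cosh2$ of the disc have area $O(\ve^2)$, and the divergence of $Y$ on them is $\tO(\ve)$. The rest of $\Sigma_i$ consists of two graphs $u^\pm$ with bounded gradient. They satisfy $u^\pm=\tO(\ve)$ and $Du^\pm=\tO(\ve/|x|)$, so $F_x-F_x^0=\tO(\ve^2/|x|)$ on them. The interior term is therefore $\tO(\ve^2\delta)$.

On the circle $|x|=\delta$ we have $Dv=\tO(\ve^{7/6}\delta^{-3/4})=\tO(\ve\delta)$. So \eqref{expansion} gives
$$Du^\pm=\pm\frac{a_i}\delta\,\mathbf n+G_i^\pm+\tO(\ve\delta).$$
After the subtraction, the boundary integrand is
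$$\frac12|Du^\pm|^2\,e\cdot\mathbf n-(e\cdot Du^\pm)(Du^\pm\cdot\mathbf n)+\tO(\ve^2)
=-\frac{a_i^2}{2\delta^2}\,e\cdot\mathbf n\mp\frac{a_i}\delta\,G_i^\pm\cdot e+\tO(\ve^2).$$
Its integral is $\mp2\pi a_iG_i^\pm\cdot e+\tO(\ve^2\delta)$. We add the two sheets and use \eqref{newforce}.
\end{proof}

\begin{proof}[Proof of theorem \ref{gluing}]
Let $K$ be given by admissibility. By proposition \ref{reduced}, for $L$ large the function $\cE_L$ has a critical point $q\in K$. For this $q$ all the forces $G_i$ vanish. The map
$$z\mapsto\Big(z_i+\frac{\Phi_i(z)}{2\pi a_i}\Big)_{1\leqslant i\leqslant n}$$
is continuous on the ball $|z|\leqslant\ve^{21/20}$, and it is $\tO(\ve^{13/12})$ by proposition \ref{flux}. As $13/12>21/20$, it maps the ball to itself. By Brouwer's theorem it has a fixed point, at which all the periods vanish.

By lemma \ref{vanish} the surface $\Sigma$ is minimal, hence smooth. Proposition \ref{embedded} gives the other properties.
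\end{proof}

\begin{rem}
When $L\to\infty$, these surfaces converge away from the origin to the umbrella with multiplicity $k$. The necks have size of order $e^{-L}$ and lie at distance $O(L^{-1/2})$ from the origin.
\end{rem}

\section{Surfaces asymptotic to a catenoid}\label{catenoid}

For two ends the symmetries make the parameter $z$ unnecessary. This lets us prescribe the behaviour at infinity.

\begin{thm}\label{twoends}
Let $g\geqslant1$. For every sufficiently small $a>0$ there is a connected properly embedded minimal surface $\Sigma_{g,a}\subset\nil$ with the following properties.
\begin{itemize}
\item[1.] It has genus $g$ and two ends, both conical.
\item[2.] It is invariant by $\iota$ and by the rotation of angle $2\pi/(g+1)$ about the $x_3$-axis.
\item[3.] Its ends are graphs $x_3=\pm\frac a2r+O(1)$. The Hausdorff distance in $\nil$ between the parts of $\Sigma_{g,a}$ and $\cC_a$ in $\{r\geqslant r_0\}$ is $O(1/r_0)$ when $r_0\to\infty$.
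\end{itemize}
\end{thm}

\begin{proof}
Take $k=2$, $n=n_1=g+1$ and $c_1=1$; then \eqref{concave} holds. Take $z=0$ and
$$q_i=\tau e^{2\pi\rmi(i-1)/n},\qquad\tau\in[\tau_0/2,2\tau_0],\qquad\tau_0=\sqrt{(n-1)/2}.$$
By uniqueness in proposition \ref{reduced} all the $a_i$ are equal. Also $\vp_1=-\vp_2$. So the group in assertion 2 preserves $S$, its normal and $\Xi$.

We carry out section \ref{necks} with invariant functions, making one change. In lemma \ref{outer} the function $v_0$ now takes the same value at all the $p_i$, and we subtract a multiple of $\nu$ instead of $J$. All the estimates persist. The surface $\Sigma(L,\tau)$ is invariant, and $v$ is constant on each boundary circle. So the boundary of $S_v$ consists of two circles $t=\pm t_\infty$. By lemma \ref{green},
$$t_\infty(L,\tau)=ne^{-L}(1+o(1)).$$

By symmetry, the periods are radial and are determined by the radial component $\Phi(L,\tau)$ of $\Phi_1$. On our configurations $\cE$ equals $n(n-1)\log\tau-n\tau^2$ plus a constant. Its derivative is positive at $\tau_0/2$ and negative at $2\tau_0$. By proposition \ref{reduced}, at these two values the radial component of $G_1$ has opposite signs and size at least $c\,\ve\sqrt L$. By proposition \ref{flux}, $\Phi$ also has opposite signs there.

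Define $L_0$ by $ne^{-L_0}=a$; it is large when $a$ is small. The function $t_\infty-a$ has opposite signs for $L=L_0-1$ and $L=L_0+1$. By the Poincar\'e--Miranda theorem, the continuous functions $\Phi$ and $t_\infty-a$ have a common zero in $[L_0-1,L_0+1]\times[\tau_0/2,2\tau_0]$. The corresponding surface is minimal by lemma \ref{vanish}. It satisfies 1 by proposition \ref{embedded}, and 2 by construction.

On its ends $x_3=rt/(2\sin s)$ and $t=\pm a+O(1/r)$, so $x_3=\pm\frac a2r+O(1)$. By \eqref{rotational}, the vertical distance to $\cC_a$ is bounded. Along the horizontal lift of the circle of radius $r$ we have $\rmd x_3=\frac12r^2\rmd\theta$. So on this curve a bounded change of height takes length $O(1/r)$. Starting from a point of either surface, we meet the other one within that length. This proves 3.
\end{proof}

\section{Appendix: proofs of lemmas \ref{three} and \ref{many}}\label{appendix}

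We use the following form of the Lyapunov--Schmidt reduction.

\begin{lemma}\label{reduction}
Let $Y$ be a closed manifold, $W$ a Euclidean space and $f(y,w)$ a smooth function on $Y\times\{w\in W;\,|w|\leqslant\delta\}$. Assume that for some $A>0$ and all $(y,w)$,
$$|f_{ww}(y,0)^{-1}|\leqslant A,\qquad|f_w(y,0)|\leqslant\frac\delta{4A},\qquad|f_{ww}(y,w)-f_{ww}(y,0)|\leqslant\frac1{4A}.$$
Then every smooth function $\tilde f$ whose first and second derivatives are close enough to those of $f$ has a critical point with $|w|<\delta$.
\end{lemma}

\begin{proof}
The map $w\mapsto w-f_{ww}(y,0)^{-1}\tilde f_w(y,w)$ has Lipschitz constant at most $1/3$, and it moves $0$ by at most $\delta/3$. So it has a unique fixed point $w(y)$, which is interior and smooth in $y$. A maximum of $y\mapsto\tilde f(y,w(y))$ gives the critical point.
\end{proof}

In both lemmas $n_1=1$. We denote by $u\in\C$ the point of level $1$. For $2\leqslant j\leqslant k-1$ we write the points of level $j$ as
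$$q_{j,h}=\tau_j\exp\Big(\frac{2\pi\rmi h}{n_j}+\rmi y_j+w_{j,h}\Big),\qquad h\in\mathbb Z/n_j\mathbb Z,\qquad\sum_h\im w_{j,h}=0,$$
where
\begin{equation}\label{radius}
2\tau_j^2=n_j-1-Q_{j-1}/c_j.
\end{equation}
We will apply lemma \ref{reduction} to $\cE$. The manifold $Y$ is the torus of the angles $y_j$, and $W$ is the space of the variables $(u,w_{j,h})$, with squared norm $|u|^2+\sum_jn_j^{-1}\sum_h|w_{j,h}|^2$. Together they form local coordinates on $\cX$, so the lemma yields condition 2 of admissibility.

We have $\cE=-c_1^2|u|^2+\sum_{j\geqslant2}(\cE_j+\cI_j)$, where
\begin{align*}
\cE_j&=2c_j^2\sum_{h<h'}\log|q_{j,h}-q_{j,h'}|-c_jQ_{j-1}\sum_h\log|q_{j,h}|-c_j^2\sum_h|q_{j,h}|^2,\\
\cI_j&=-c_jc_{j-1}\sum_{h,h'}\log\Big|1-\frac{q_{j-1,h'}}{q_{j,h}}\Big|.
\end{align*}
The expansion of $\cE_j$ is the classical computation for a ring of vortices \cite{Hav}. We drop the index $j$ and write $N=n_j$. Then
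$$\log|q_h-q_{h'}|=\log\tau+\re\frac{w_h+w_{h'}}2+\log\Big|2\sinh\Big(\frac{\pi\rmi(h-h')}N+\frac{w_h-w_{h'}}2\Big)\Big|.$$
The linear terms of the last logarithm cancel in the sum over pairs. So the linear part of $\cE_j$ is $c_j^2(N-1-Q_{j-1}/c_j-2\tau^2)\sum_h\re w_h$, which vanishes by \eqref{radius}.

The quadratic term of the last logarithm is $\re(w_h-w_{h'})^2/\big(8\sin^2\frac{\pi(h-h')}N\big)$. Write
$$\re w_h=\sum_{l=0}^{N-1}\xi_le^{2\pi\rmi lh/N},\qquad\im w_h=\sum_{l=1}^{N-1}\eta_le^{2\pi\rmi lh/N}.$$
Using $\sum_{h=1}^{N-1}\sin^2\frac{\pi lh}N\big/\sin^2\frac{\pi h}N=l(N-l)$, we find that the quadratic part of $\cE_j$ is
\begin{equation}\label{ring}
\frac{Q_j^2}{2N}\bigg(\sum_{l=0}^{N-1}\big(l(N-l)-4\tau^2\big)|\xi_l|^2-\sum_{l=1}^{N-1}l(N-l)|\eta_l|^2\bigg).
\end{equation}

\begin{proof}[Proof of lemma \ref{three}]
Here $Q_1=c_1$ and $Q_2=N=n_2$, so \eqref{concave} holds. By \eqref{radius} we have $0<4\tau^2<N-1$. By rotation invariance we may take $y_2=0$.

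Put $\hat w_l=\xi_l+\rmi\eta_l$. Since $N\geqslant3$, the sums $\sum q_h^{-1}$ and $\sum q_h^{-2}$ vanish at $w=0$. So $\cI_2$ has no linear part, and its quadratic part is $-(c_1N/\tau)\re(u\hat w_1)$. In particular the origin of $W$ is a critical point.

By \eqref{ring}, the Hessian is non-degenerate on the modes $l\ne\pm1$. On the remaining variables the quadratic part of $\cE$ is
$$N(N-1)\re(\hat w_1\hat w_{-1})-2\tau^2N\big(|\hat w_1|^2+|\hat w_{-1}|^2\big)-c_1^2|u|^2-\frac{c_1N}\tau\re(u\hat w_1).$$
It is negative definite in $(u,\hat w_{-1})$. Maximizing in these variables leaves
$$\Big(\frac{N^2}{4\tau^2}+\frac{N(N-1)^2}{8\tau^2}-2\tau^2N\Big)|\hat w_1|^2,$$
which is positive definite because $4\tau^2<N-1$. So the Hessian is non-degenerate on $W$, and lemma \ref{reduction} applies with $\delta$ small.
\end{proof}

\begin{proof}[Proof of lemma \ref{many}]
Take $Q_j=\sqrt j$ and $c_j=Q_j/n_j$ for $1\leqslant j\leqslant k-1$. Then \eqref{concave} holds. Let $B$ be a large integer, to be fixed in terms of $k$. For a large integer $M$ take
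$$n_1=1,\qquad n_j=B^jM\quad(2\leqslant j\leqslant k-2),\qquad B^{k-1}M\leqslant n_{k-1}\leqslant2B^{k-1}M.$$
As $M$ runs through the large integers, the sums $\sum n_j$ cover all large integers. So it suffices to check the hypotheses of lemma \ref{reduction} for $M$ large.

By \eqref{radius}, when $M\to\infty$ we have
$$\frac{4\tau_j^2}{n_j}\to2\Big(1-\sqrt{1-1/j}\Big)\in(0,1).$$
Also $l(n_j-l)/n_j\geqslant1-1/n_j$ for $l\ne0$. By \eqref{ring}, the Hessian of $-c_1^2|u|^2+\sum\cE_j$ at the origin of $W$ thus has an inverse bounded in terms of $k$ only.

For $j\geqslant3$ we have $\tau_{j-1}/\tau_j\leqslant C_kB^{-1/2}$. Each logarithm in $\cI_j$ is a function of $w_{j-1,h'}-w_{j,h}$ with second derivatives $O(\tau_{j-1}/\tau_j)$, and its coefficient is $Q_jQ_{j-1}/(n_jn_{j-1})$. So the Hessian of $\cI_j$ has norm at most $C_kB^{-1/2}$. In the same way the Hessian of $\cI_2$ is $O(1/\tau_2)$. We fix $B$ so large that $\tau_{j-1}/\tau_j\leqslant1/2$ and that, for $M$ large, the Hessian of $\cE$ on $W$ has an inverse bounded by a constant $A$, uniformly in $y$.

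At the origin of $W$ the gradients of the $\cE_j$ and of $\cI_2$ vanish. For $j\geqslant3$ we sum over one of the two regular polygons, using
$$\sum_{h=0}^{N-1}\log|1-e^{2\pi\rmi h/N}X|=\log|1-X^N|.$$
This shows that the gradient of $\cI_j$ at the origin is at most $M^C2^{-M}$, with $C$ independent of $M$.

Finally, on the ball of radius $M^{-2}$ of $W$ we have $|w_{j,h}|=O(M^{-3/2})$. So the angles between consecutive points of a polygon stay comparable to $1/M$, and the third derivatives of $\cE$ are at most $M^C$ on this ball. The hypotheses of lemma \ref{reduction} therefore hold with $\delta=M^{-C-2}$, for $M$ large.
\end{proof}

\end{document}
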